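\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Result}[Theorem]{Result}
\newtheorem{Rem}[Theorem]{Remark}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bad}{\mathcal{B}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Giant nodal components]{Giant nodal components of Gaussian Laplace eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $d\ge3$, with probability tending to one, a random spherical harmonic of high degree has nodal domains of both signs with macroscopic volume, and a nodal component which carries a fixed proportion of the nodal volume. On $\mathbb S^3$ the genus of this component is at least a constant times the cube of the degree. We prove corresponding statements for monochromatic random waves on any closed manifold of dimension at least three and for equidistributed arithmetic random waves. The main step is the construction of a random surface on which the limiting Euclidean wave is supercritical.
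\end{abstract}
\maketitle

\section{Introduction}

\subsection{Laplace eigenfunctions and nodal sets}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d$. The \emph{nodal components} of $f:M\to\re$ are the connected components of $\{f=0\}$, and its \emph{nodal domains} are those of $\{f\ne0\}$. We consider Gaussian combinations of Laplace eigenfunctions with eigenvalues close to $\lambda^2$. At scale $1/\lambda$ they resemble the \emph{monochromatic random wave} (MRW), the centered Gaussian field on $\re^d$ with covariance $K(|x-y|)$, where
\[
K(u):=\e\cos(u\theta_1),\qquad \theta\text{ uniform on }\mathbb S^{d-1}.
\]

\subsection{Motivation}
Such a function has of the order of $\lambda^d$ nodal components. The limit laws and concentration inequalities for this number rest on \emph{semi-locality}: almost all components have diameter comparable to $1/\lambda$. The remaining components are discarded because they are few. They may nevertheless hold much of the volume and topology of the nodal set.

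Simulations by Barnett suggest that this happens in dimension three, where one nodal surface spreads through the whole picture. Sarnak \cite{Sar} conjectured that the nodal set of the MRW percolates when $d\ge3$; see \cite[Section 1.2]{DRRV} for the statement and the simulations. For eigenfunctions themselves more is needed, since an unbounded component of the local limit need not come from a component of macroscopic volume. Our aim is to prove that such components exist.

\subsection{Prior work}
\subsubsection{Counting nodal components}
Nazarov and Sodin proved exponential concentration of the component count on $\mathbb S^2$ \cite{NS} and a law of large numbers in all dimensions \cite{NS2}. Priya \cite{Pri} proved semi-locality with exponentially small failure probability for planar waves, and for small balls in $\mathbb S^2$ and $\mathbb T^2$, and deduced concentration there. Sarnak and Wigman \cite{SW} showed that the topological type of a typical component has a limit law. Beliaev, Muirhead and Wigman \cite{BMW} related the loss of mean in such limit laws to percolation.

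\subsubsection{Dimension two}
Here the nodal level is critical.

\begin{Result}[Muirhead, Rivera, Vanneuville \cite{MRV}]
For the MRW on $\re^2$, almost surely $\{f\ge\ell\}$ has an unbounded component if $\ell<0$, and has none if $\ell>0$.
\end{Result}

Muirhead and Wigman \cite{MW} obtained giant components for supercritical excursion sets on $\mathbb S^2$. These occur at non-zero levels.

\subsubsection{Higher dimensions}
\begin{Result}[Duminil-Copin, Rivera, Rodriguez, Vanneuville \cite{DRRV}]
Let $d\ge3$ and let $f$ be the convolution of white noise with a non-zero, non-negative, radial, smooth kernel of sufficiently fast decay. Then almost surely $\{f=0\}$ has an unbounded component in a sufficiently thick slab.
\end{Result}

The MRW has oscillating, non-integrable correlations and is not of this form. Rivera \cite{Riv} proved Sarnak's conjecture for sufficiently large $d$ by comparison with the Bargmann--Fock field.

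\subsection{Main results}
From now on $d\ge3$. We say that a family $(f_\lambda)$ of random functions on $M$ \emph{has a giant} if there is $c>0$ such that the following hold with probability tending to one as $\lambda\to\infty$.
\begin{enumerate}[label=(G\arabic*)]
\item There are a positive and a negative nodal domain, each of volume at least $c$.
\item There is a nodal component of $(d-1)$-dimensional volume at least $c\lambda$.
\item If $d=3$, there is a nodal component $\Sigma$ with $\dim H_1(\Sigma;\Z_2)\ge c\lambda^3$.
\end{enumerate}
In the examples below the whole nodal set has expected volume $O(\lambda)$, by the Kac--Rice formula. So (G2) concerns a fixed proportion of it.

\subsubsection{Random spherical harmonics}
\begin{Theorem}\label{thmsph}
The Gaussian spherical harmonics of degree $\lambda=n$ on $\mathbb S^d$ have a giant. When $d=3$, one component satisfies both \textup{(G2)} and \textup{(G3)}.
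\end{Theorem}

\subsubsection{Random waves on manifolds}
Let $(\phi_j)$ be an orthonormal basis of $L^2(M)$ with $\Delta\phi_j+\lambda_j^2\phi_j=0$, and let $(a_j)$ be independent standard Gaussians.

\begin{Theorem}\label{thmman}
Let $\eta>0$ and $\lambda^{\eta}\le W(\lambda)\le\lambda^{1-\eta}$. On every closed connected $M$, the functions $\sum_{\lambda-W<\lambda_j\le\lambda}a_j\phi_j$ have a giant.
\end{Theorem}

\subsubsection{Arithmetic random waves}
\begin{Theorem}\label{thmarw}
Let $\eta>0$. Let $n\to\infty$ through integers for which $\{k/\sqrt n:k\in\Z^d,\ |k|^2=n\}$ is non-empty and has spherical cap discrepancy at most $n^{-\eta}$. Then the Gaussian eigenfunctions of frequency $\lambda=2\pi\sqrt n$ on $\re^d/\Z^d$ have a giant.
\end{Theorem}

\begin{Rem}
We do not prove that the giant is unique, or that its normalized volume converges.
\end{Rem}

\subsection{Common proof}
The three theorems are instances of one statement. Let $f_\lambda$ be smooth centered Gaussian fields on $M$. In the following assumptions, distances and derivatives refer to the metric $\lambda^2g$.
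\begin{enumerate}[label=(A\arabic*)]
\item For every $k\ge0$, $\e|\nabla^kf_\lambda(x)|^2$ is bounded uniformly in $x$ and $\lambda$.
\item There is $\beta\in(0,1]$ such that for large $\lambda$,
\[
|\e f_\lambda(x)f_\lambda(y)-K(\dist(x,y))|\le\lambda^{-\beta}\quad\text{whenever }\dist(x,y)\le\lambda^\beta .
\]
\end{enumerate}

\begin{Theorem}\label{common}
Under \textup{(A1)} and \textup{(A2)}, the family $(f_\lambda)$ has a giant. If $d=3$ and $b_1(M)=0$, one component satisfies both \textup{(G2)} and \textup{(G3)}.
\end{Theorem}

No assumption is made on correlations at macroscopic distances. The Euclidean part of the proof also gives Sarnak's statement, with paths in arbitrarily thin slabs.

\begin{Theorem}\label{thmeuc}
Let $f$ be the MRW on $\re^d$ and let $t_0>0$. There is $\delta>0$ such that almost surely both $\{f>\delta\}$ and $\{f<-\delta\}$ contain unbounded paths in $\re^2\times[-t_0,t_0]\times\{0\}^{d-3}$, and $\{f=\ell\}\cap(\re^3\times\{0\}^{d-3})$ has an unbounded component for every $|\ell|\le\delta$.
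\end{Theorem}

\subsection{Plan of the paper}
Section \ref{secidea} describes the method and Section \ref{secprelim} collects the tools. Section \ref{secsurf} constructs the surface and proves Theorem \ref{thmeuc}. Theorem \ref{common} is proved in Section \ref{seccommon}, and Section \ref{secex} checks its assumptions in the three examples.

\section{Discussion and idea of the proof}\label{secidea}

\subsection{The challenge}
On a plane the zero level is critical, so a definite gain must come from the third dimension. For Bernoulli percolation such gains come from local changes of the configuration. An eigenfunction admits no local change, and the FKG inequality is not available for gluing paths. There is also a second difficulty. To build a macroscopic component on $M$, we must join pieces found in different small balls, and paths in three dimensions have no reason to meet.

\subsection{Idea of the proof}
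We handle both problems by working on a random surface, where crossing paths do meet.

\subsubsection*{i. Choosing the surface}
From noisy local observations of $f$ we extract independent signs. Given these signs, $f$ is, up to a small uniform error, a symmetric field plus an explicit bias. The signs are extracted in three rounds, each adapted to the earlier ones. This makes the bias at least a constant times $t$ at \emph{every} point of a certain graph of height $O(t)$.

\subsubsection*{ii. Crossings of squares}
The symmetric part crosses a square of side $s$ at a level which has mean zero and fluctuations $O(1/\sqrt{\log s})$. As in \cite{MRV}, following \cite{Cha}, this comes from hypercontractivity. The gradient is spread out by the averaging trick of Benjamini, Kalai and Schramm \cite{BKS}. We take $t=A/\sqrt{\log s}$ with $A$ large. The bias then exceeds the fluctuations, while a change of one sign is still dominated by a cheap Cameron--Martin shift.

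\subsubsection*{iii. From squares to all paths}
A path which crosses no square is extremely tortuous, in the spirit of Aizenman and Burchard \cite{AB}. Over many scales it would be too long to fit in a ball. Combined with sprinkled decoupling, this shows that the negative set of $f$ on the surface has only small components.

\subsubsection*{iv. Passing to manifolds}
The surface is chosen by a local rule, which can be run along a whole geodesic of $M$. The noise in the observations makes the rule insensitive to small errors in the field. Most pairs of points on the geodesic are therefore joined, and averaging over geodesics yields a giant. Perpendicular surfaces for $f$ and $-f$ carry linked circuits, and these give the genus bound.

\section{Preliminaries}\label{secprelim}

\subsection{Functions of Gaussians and signs}
Let $\omega=(X,\ep)$, where $X=(X_p)$ is a centered Gaussian vector and $\ep=(\ep_i)$ is an independent vector of independent uniform signs. We call $G(X,\ep)$ \emph{$\Lambda$-Lipschitz} if, for each $\ep$, it is so as a function of $X$ in the supremum norm. Let $D_iG$ be half the difference between the values of $G$ at $\ep_i=1$ and $\ep_i=-1$. To obtain $\omega^u$, replace $X$ by $e^{-u}X+\sqrt{1-e^{-2u}}X'$, with $X'$ an independent copy, and resample each sign with probability $1-e^{-u}$.

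\begin{Result}[Semigroup formula and hypercontractivity; see \cite{Cha,OD}]\label{semigroup}
For smooth Lipschitz $G$,
\[
\Var G=\int_0^\infty e^{-u}\,\e\Big[\sum_{p,q}\Cov(X_p,X_q)\,\partial_pG(\omega)\partial_qG(\omega^u)+\sum_iD_iG(\omega)D_iG(\omega^u)\Big]du .
\]
Moreover, $\e[U(\omega)U'(\omega^u)]\le\|U\|_{1+e^{-u}}\|U'\|_{1+e^{-u}}$ for all bounded $U,U'$.
\end{Result}

Note that $\|U\|_{1+e^{-u}}^2\le(\e|U|)^{1+\tanh(u/2)}$ when $|U|\le1$. The next lemma is a multiplicative variant of Muirhead's sprinkled decoupling inequality \cite{Mui}.

\begin{Lemma}\label{decouple}
Let $G_1,G_2$ be $\Lambda$-Lipschitz with values in $[0,1]$. Suppose that they depend on disjoint sets of signs, and on disjoint sets $I_1,I_2$ of Gaussian coordinates with $|\Cov(X_p,X_q)|\le\rho$ on $I_1\times I_2$. If $\p(G_j>0)\le\pi_0<1$ for $j=1,2$, then
\[
\p(G_1=G_2=1)\le4\pi_0^2\exp(\Lambda^2\rho\log^2\pi_0).
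\]
\end{Lemma}
\begin{proof}
Put $\mu=\log(1/\pi_0)$ and $\Phi=e^{\mu(G_1+G_2)}$. Let $\e_\theta$ denote expectation after the covariances between $I_1$ and $I_2$ are multiplied by $\theta\in[0,1]$. For smooth $G_j$, Gaussian interpolation gives
\[
\frac d{d\theta}\e_\theta\Phi=\mu^2\sum_{p\in I_1,\,q\in I_2}\Cov(X_p,X_q)\,\e_\theta[\Phi\,\partial_pG_1\partial_qG_2]\le\mu^2\Lambda^2\rho\,\e_\theta\Phi .
\]
Hence $\e_1\Phi\le e^{\mu^2\Lambda^2\rho}\e_0\Phi$, and mollification extends this to all Lipschitz $G_j$. By independence, $\e_0\Phi\le(1+\pi_0e^\mu)^2=4$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Extracting a sign from a Gaussian}
The point of the next lemma is that its error bound is uniform.

\begin{Lemma}\label{split}
For $0<a<1$ there is an odd $1$-Lipschitz function $\sigma$ with $|\sigma|\le a$ and the following property. If $y$ is a standard Gaussian and $\ep$ is an independent uniform sign, there is a standard Gaussian $w=w(y,\ep)$ with
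\[
|w-y-\sigma(y)-a\ep|\le3a^2 .
\]
\end{Lemma}
\begin{proof}
Let $\nu$ be the probability law with density proportional to $e^{-x^2/2}/\cosh(ax)$. Let $\tau$ be the increasing map sending $\mathcal N(0,1)$ to $\nu$, and put $\sigma(x)=\tau(x)-x$. The map $\tau$ is odd. Since $\log\cosh$ is convex, $\tau$ is $1$-Lipschitz by Caffarelli's contraction theorem \cite{Caf}, and hence so is $\sigma$. The density of $\nu$ relative to $\mathcal N(a,1)$ is decreasing, so $\tau(x)\le x+a$. Oddness gives $|\sigma|\le a$.

The density of $Z=\tau(y)+a\ep$ relative to $\mathcal N(0,1)$ is proportional to
\[
\frac12\Big(\frac{e^{ax}}{\cosh(ax-a^2)}+\frac{e^{-ax}}{\cosh(ax+a^2)}\Big)\in[e^{-a^2},e^{a^2}].
\]
Thus the tails of $Z$ and of $\mathcal N(0,1)$ agree up to a factor $e^{\pm2a^2}$. Let $w$ be the increasing function of $Z$ which is standard Gaussian. It has the same sign as $Z$. On $[0,\infty)$ the logarithm of the Gaussian tail has derivative at most $-\sqrt{2/\pi}<-2/3$, so $|w-Z|\le3a^2$.
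\end{proof}

\subsection{Planar paths}
A path of diameter $D$ is \emph{$\alpha$-thin} if it lies in a $D\times(1-\alpha)D$ rectangle and touches both short sides.

\begin{Lemma}\label{tort}
Let $J\in\mathbb N$ and $\alpha=1/(4J)$. Suppose that a path of diameter $D$ has no $\alpha$-thin subpath of diameter at least $3D/4$. Then it has $J$ subpaths, over non-overlapping time intervals, each of diameter at least $D/3$.
\end{Lemma}
\begin{proof}
Take a subpath of diameter $D'\ge3D/4$, and shorten it so that its endpoints $p,p'$ realize the diameter. Let $e$ be a unit vector perpendicular to $p'-p$. As the subpath is not thin, it visits points $q,q'$, in this order, with $|(q'-q)\cdot e|\ge(1-\alpha)D'$. Since $(p'-p)\cdot e=0$,
\[
|q-p|+|p'-q'|\ge(1-\alpha)D'.
\]
So one of the two end pieces has diameter at least $(1-\alpha)D'/2$. Set it aside and repeat with the piece from $q$ to $q'$, whose diameter is at least $(1-\alpha)D'$. Starting from the whole path, this can be done $J$ times because $(1-\alpha)^J\ge3/4$.
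\end{proof}

We also use three standard facts.
\begin{itemize}
\item In a rectangle or annulus, either an open set contains a crossing or circuit, or a connected subset of its complement crosses in the transverse direction.
\item If a closed set separates two points of a rectangle or of $\re^3$, then one of its components does.
\item For continuous $V$ and $\ell<\ell'$, a connected subset of $\{V\le\ell\}$ lies in a path-connected subset of $\{V<\ell'\}$.
\end{itemize}

\section{A surface on which the wave is supercritical}\label{secsurf}

In this section $f$ is the MRW on $\re^d$. Points of $\re^3\times\{0\}^{d-3}$ are written $(x,z)$, with $x\in\re^2$. The covariance of $f$ and all its derivatives are $O(1/r)$ at distance $r$.

We choose, in this order, $a$ small, $L$ large, $A$ large and $s$ large, and we set
\[
t:=A/\sqrt{\log s}.
\]
Constants $C$ never depend on $A$ or $s$. They may depend on $a$ and $L$ only after these are fixed in Step 2.

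\subsection*{Step 1: Wave packets and observations}
For $\theta$ uniform on $\mathbb S^{d-1}$, the pair $(\theta_1,\theta_2)$ has a smooth positive density $\mathsf p(k)$ on the open unit disc. Given $(\theta_1,\theta_2)=k$, the coordinate $\theta_3$ is distributed as $\rho\Theta$. Here $\rho=\sqrt{1-|k|^2}$, and $\Theta$ is the first coordinate of a uniform point of $\mathbb S^{d-3}$, which is a random sign if $d=3$.

Fix a radial Schwartz function $\Pi\ge0$ of integral one, with $\widehat\Pi$ supported in $\{|k|\le1/2\}$. For real $\varphi\in L^2(\re^2)$ define
\begin{align*}
\mathsf E\varphi(x,z)&:=\frac1{4\pi^2}\int e^{ik\cdot x}\widehat\varphi\,\widehat\Pi\;\e\cos(z\rho\Theta)\,dk,\\
\mathsf O\varphi(x,z)&:=\frac1{4\pi^2}\int e^{ik\cdot x}\widehat\varphi\,\widehat\Pi\;\frac{\e[\Theta\sin(z\rho\Theta)]}{\rho\,\e\Theta^2}\,dk .
\end{align*}
These are the covariances of $f(x,z)$ with, respectively,
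\begin{equation}\label{obs}
I^e\varphi:=\int f(x',0)\,\varphi^e(x')\,dx',\qquad I^o\varphi:=\int\partial_zf(x',0)\,\varphi^o(x')\,dx',
\end{equation}
where $\widehat{\varphi^e}=\widehat\varphi\,\widehat\Pi/(4\pi^2\mathsf p)$ and $\widehat{\varphi^o}=\widehat{\varphi^e}/(\rho^2\e\Theta^2)$. Both variables have variance at most $C\|\varphi\|_2^2$. If $\varphi$ is a Schwartz function, so are $\varphi^e$ and $\varphi^o$.

Call the points $i\in L\Z^2$ \emph{sites}. The \emph{class} of $i$ is the number of odd coordinates of $i/L$. Let $\Gamma$ be the group generated by the translations in $2L\Z^2$ and the quarter-turn about the origin. Choose a $\Gamma$-equivariant family of smooth functions $0\le\chi_i\le1$, supported in $B(i,2L)$, such that
\begin{itemize}
\item functions of the same class have disjoint supports;
\item $\max_i\chi_i=1$ everywhere.
\end{itemize}
For $L=1$ such a family comes from thickening the vertices, the shortened edges and the shrunken faces of the grid $2\Z^2$. For general $L$ we dilate it. Write $j\prec i$ if $j$ has smaller class than $i$ and the supports of $\chi_i$ and $\chi_j$ meet. Put
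\[
I_{ii}=I^o\chi_i,\quad v_{ii}=\mathsf O\chi_i,\qquad I_{ij}=I^e(\chi_i\chi_j),\quad v_{ij}=\mathsf E(\chi_i\chi_j)\quad(j\prec i).
\]
For $|z|\le1$, both $\mathsf E\varphi(\cdot,z)$ and $z^{-1}\mathsf O\varphi(\cdot,z)$ are convolutions of $\varphi$ with kernels of the form $\Pi+z^2\Pi_z$, with $\Pi_z$ bounded in Schwartz space. Also $\sum_i|\nabla\chi_i|\le C/L$. Therefore, for $|z|\le3t$,
\begin{equation}\label{packets}
\sum_i\Big(|v_{ii}-z\chi_i|+t\sum_{j\prec i}|v_{ij}-\chi_i\chi_j|\Big)\le Ct(L^{-1}+t^2),\qquad\sum_{i,j}|\partial_zv_{ij}(x,0)|\le C .
\end{equation}

The covariance matrix of $I=(I_{ij})$ has norm at most $CL^2$. Fix $\kappa=\kappa(L)\in(0,1/100]$ with $\kappa^2\Cov(I)\le\frac12\mathrm{Id}$. Let $N$ be a centered Gaussian family, independent of $f$, with covariance $\mathrm{Id}-\kappa^2\Cov(I)$. The \emph{observations}
\[
\zeta:=\kappa I+N
\]
are independent standard Gaussians, and $f_1:=f-\kappa\sum\zeta_{ij}v_{ij}$ is independent of them. For a linear functional $Z$ of $f$ we have $\kappa^2\sum\Cov(Z,I_{ij})^2\le\frac12\Var Z$. Thus $\Cov(f_1)\ge\frac12\Cov(f)$ as quadratic forms, and
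\begin{equation}\label{CM}
\text{$\mathsf E\varphi$ has norm at most $C\|\varphi\|_2$ in the Cameron--Martin space of $f_1$.}
\end{equation}

\subsection*{Step 2: The signs and the bias}
We define signs $\ep_i$ for the classes $0,1,2$ in turn. Write $\zeta_i=(\zeta_{ii},(\zeta_{ij})_{j\prec i})$, and define $v_i$ likewise. Let $u_i$ be the unit vector in the direction $(1,(-t\ep_j)_{j\prec i})$, and put $w_i=\zeta_i\cdot u_i$. Using an independent uniform variable $U_i$, sample $(y_i,\ep_i)$ from the conditional law of $(y,\ep)$ given $w=w_i$ in Lemma \ref{split}. Note that $\ep_i$ is a function of the pairs $(\zeta_j,U_j)$ with $|j-i|\le10L$. Set
\[
\xi_i:=\zeta_i+(y_i-w_i)u_i,\qquad f^0:=f_1+\kappa\sum_i\xi_i\cdot v_i .
\]
Given the earlier classes, the pairs $(\xi_i,\ep_i)$ of one class are independent, and each consists of a standard Gaussian vector and an independent uniform sign. Hence $(f^0,\xi)$ has the law of $(f,\zeta)$, and $\ep$ is a family of independent uniform signs, independent of $(f^0,\xi)$. Moreover $y_i=\xi_i\cdot u_i$.

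Define $Y=\sum_i\ep_i\chi_i$ and $Y_i=\sum_{j\prec i}\ep_j\chi_j$, so that $|Y|\le3$ and $|Y_i|\le2$. Let
\[
P(x,z):=\kappa\sum_i\big(a\ep_i+\sigma(y_i)\big)\chi_i(x)\big(z-tY_i(x)\big).
\]
We have $f-f^0=\kappa\sum_i(w_i-y_i)\,u_i\cdot v_i$. By Lemma \ref{split} and \eqref{packets},
\[
|f-f^0-P|\le C\kappa at\,(a+L^{-1}+t^2)\qquad\text{for }|z|\le3t.
\]
We now fix $a$ and $L$ so that, for all small $t$,
\begin{equation}\label{error}
|f-f^0-P|\le\delta:=\kappa at/8\quad(|z|\le3t),\qquad|\partial_z(f-f^0)(x,0)|\le1 .
\end{equation}

Put $h=tY$. From $Y^2=\sum\chi_i^2+2\sum\ep_i\chi_iY_i$ we obtain the identity behind the construction:
\[
\sum_i\ep_i\chi_i(Y-Y_i)=\frac12\Big(Y^2+\sum_i\chi_i^2\Big)\ge\frac12 .
\]
It follows that at every point
\begin{equation}\label{gain}
P(x,h(x))\ge4\delta+S(x),\qquad S:=\kappa t\sum_i\sigma(\xi_i\cdot u_i)\chi_i(Y-Y_i).
\end{equation}
We also record that $|S|\le t$, $|P|\le t$ and $|\partial_zP|\le1$ for $|z|\le3t$.

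\subsection*{Step 3: The surface and a symmetric comparison field}
Let $\Xi(x)=\sup_{|z|\le3t}|\partial_z^2f^0(x,z)|$. Set $b=C_0A$, where the constant $C_0\ge2$ is so large that
\begin{equation}\label{curv}
\sup_x\p\Big(\sup_{B(x,2s)}\Xi>\frac b{3t}-1\Big)\to0\qquad(s\to\infty).
\end{equation}
This is possible by the Gaussian tail of local suprema, since $b/t=C_0\sqrt{\log s}$. We modify the graph of $h$ where the vertical derivative $f_z(x):=\partial_zf(x,0)$ is large:
\begin{equation}\label{surface}
H:=h+\min\{1,(|f_z|/b-2)_+\}\,(3t\sgn f_z-h),\qquad V(x):=f(x,H(x)).
\end{equation}
The function $H$ is continuous, and $|H|\le3t$. Writing $[\,\cdot\,]$ for truncation to the interval $[-15bt,15bt]$, define
\begin{gather*}
R(x):=f^0(x,0)+\big[f^0(x,h(x))-f^0(x,0)\big]+S(x),\\
R^*:=\min\Big\{R,\ \frac b{3t}-1-\Xi\Big\},\qquad\bad:=\{R^*\le-\delta\}.
\end{gather*}

\begin{Lemma}\label{lift}
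$\{V\le2\delta\}\subseteq\bad$.
\end{Lemma}
\begin{proof}
Fix $x\notin\bad$ and omit it from the notation. Then $3t\Xi\le b$. On $[-3t,3t]$, the $z$-derivatives of both $f^0$ and $f^0+P$ are therefore within $2b$ of $f_z$.

Suppose first that $f^0(h)-f^0(0)\ge-15bt$, so that $R\le f^0(h)+S$. If $H\ne h$, then $|f_z|>2b$ and the move from $h$ to $H$ increases $f^0+P$. By \eqref{gain}, $(f^0+P)(H)\ge R+4\delta$.

Otherwise $3t(|f_z|+2b)>15bt$. Then $|f_z|>3b$, so $H=3t\sgn f_z$ and $f^0(H)\ge f^0(0)$. Thus
\[
(f^0+P)(H)\ge f^0(0)-t\ge R+15bt-2t\ge R+4\delta.
\]
In both cases \eqref{error} gives $V\ge R+3\delta>2\delta$.
\end{proof}

The remaining steps prove the following estimate.

\begin{Prop}\label{decay}
If $A$ and then $s$ are large enough, there is $C_s<\infty$ such that for all $x\in\re^2$ and $r\ge1$,
\[
\p\big(\bad\text{ contains a path of diameter at least }r/1000\text{ meeting }B(x,r)\big)\le C_s\,e^{-r^{1/12}} .
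\]
\end{Prop}

Let $X$ be the Gaussian family formed by $f^0(x,z)$ and $\partial_z^2f^0(x,z)$, which we regard as located at $x$, and by $\xi_{ij}$, located at $i$. Here $|z|\le3t$. We use the following properties, all immediate from the definitions.
\begin{enumerate}[label=(P\arabic*)]
\item The law of $R$ is invariant under $\Gamma$ and under $R\mapsto-R$. The latter holds because $R$ is odd in $X$ for fixed $\ep$.
\item $R(x)$ and $R^*(x)$ are $C$-Lipschitz in $X$ and depend only on coordinates and signs located in $B(x,10L)$. Coordinates at distance $r$ have covariance at most $C/(1+r)$ in absolute value.
\item Changing $\ep_i$ changes $R$ by at most $\theta_0:=32bt$, and only in $B(i,10L)$.
\item Adding a function $e\ge0$ to $f^0$, with $\xi$ and $\ep$ fixed, increases $R(x)$ by at least $\min_{|z|\le3t}e(x,z)$.
\end{enumerate}
The crossing levels below are monotone functions of $R$ or $R^*$, and are $1$-Lipschitz in the supremum norm. Restricting to a fine grid, interpolating linearly and mollifying in $X$ approximates them in $L^2$ by smooth functions of finitely many variables. These operations preserve the Lipschitz bounds and the inequalities implied by (P3) and (P4). We apply Result \ref{semigroup} and the proof of Lemma \ref{decouple} to the approximations and pass to the limit without further mention.

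\subsection*{Step 4: Crossings of squares}
Fix $J=100^{12}$ and $\alpha=1/(4J)$. Let $\sqrt s\le r\le s$. Let $Q$ be a square of any orientation, with center in $2L\Z^2$, side in $[r,40r]$, and a marked pair of opposite sides. Define
\[
T(Q):=\inf_\gamma\max_\gamma R,
\]
where $\gamma$ ranges over paths in $Q$ joining the marked sides. Let $G_Q$ be the average of $T(Q+v)$ over $v\in2L\Z^2\cap B(0,\alpha r)$.

\begin{Lemma}\label{squares}
For $s\ge s_0(A)$, we have $\p(G_Q\le-\delta/2)\le C/A^2$.
\end{Lemma}
\begin{proof}
By planar duality, $T(Q)$ equals the supremum of $\min_\gamma R$ over paths joining the other two sides. The quarter-turn about the center of $Q$ belongs to $\Gamma$. So (P1) shows that $T(Q)$ has a symmetric law, and $G:=G_Q$ has mean zero. Since $\delta^2\log r\ge A^2/C$, it suffices by Chebyshev's inequality to prove that $\Var G\le C/\log r$. We estimate the two terms in Result \ref{semigroup}.

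\emph{The Gaussian term.} For $B\subset\re^2$, let $\mu(B)$ be the average over $v$ of $\sum_p|\partial_pT(Q+v)|$, where the sum is over coordinates located in $B$. The total mass of $\mu$ is at most $C$. There are at least $r^2/C$ translations $v$, and a given point lies in $B-v$ for at most $C(1+\diam B)^2$ of them. Translation invariance therefore gives
\begin{equation}\label{spread}
\e\mu(B)\le C(1+\diam B)^2/r^2 .
\end{equation}
Tile the plane by boxes of side $\sqrt r$. Pairs of coordinates in boxes which do not touch contribute at most $Cr^{-1/2}$ to the expectation in Result \ref{semigroup}. By hypercontractivity and \eqref{spread}, the other pairs contribute at most
\[
C\sum_B(\e\mu(B))^{1+\tanh(u/2)}\le Cr^{-\tanh(u/2)}.
\]

\emph{The sign term.} Let $\psi(x)=(1+|x|)^{-3}$. The function $\mathsf E\psi(\cdot,0)=\Pi*\psi$ is comparable to $\psi$, and $|\mathsf E\psi(x,z)-\mathsf E\psi(x,0)|\le Cz^2\psi(x)$. For small $t$, a translate $e_i$ of a fixed multiple of $\mathsf E\psi$ thus satisfies, on $|z|\le3t$,
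\[
0\le e_i(x,z)\le C\psi(x-i),\qquad e_i\ge1\text{ for }x\in B(i,10L).
\]
Regard $G$ as a function of the independent variables $f_1,\xi,\ep$. By (P3) and (P4),
\[
2|D_iG|\le G(f_1+\theta_0e_i)-G(f_1-\theta_0e_i)=\int_{-\theta_0}^{\theta_0}\partial_{e_i}G(f_1+\theta e_i)\,d\theta .
\]
Here $0\le\partial_{e_i}G\le C$, and \eqref{spread} gives $\e\,\partial_{e_i}G\le C/r^2$. By \eqref{CM} and the Cameron--Martin formula, there is a centered Gaussian $Z_i$ of variance at most $C$ such that
\[
\e\,\partial_{e_i}G(f_1+\theta e_i)\le\e[e^{\theta Z_i}\,\partial_{e_i}G].
\]
For a suitable $C$, the event $\{|Z_i|>C\sqrt{\log s}\}$ contributes at most $s^{-10}$ to the right side. Off this event, $e^{\theta Z_i}$ is bounded in terms of $A$ alone, because $\theta_0\sqrt{\log s}=32C_0A^2$. As $\theta_0\to0$ when $s\to\infty$, we conclude that $|D_iG|\le1$ and $\e|D_iG|\le r^{-2}$ for $s\ge s_0(A)$. Only $Cr^2$ signs affect $G$, so the sign term is at most $Cr^{-2\tanh(u/2)}$.

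Integrating both bounds against $e^{-u}du$ gives $\Var G\le C/\log r$.
\end{proof}

\subsection*{Step 5: Crossings of annuli at scale $s$}
An \emph{$(x,r)$-crossing} is a path in $\overline B(x,2r)$ from $\overline B(x,r)$ to $\partial B(x,2r)$. Let $q=10^{-30}$.

\begin{Lemma}\label{seed}
If $A$ and then $s$ are large enough, then for every $x$ the set $\{R^*<-2\delta/3\}$ contains an $(x,s)$-crossing with probability at most $2q$.
\end{Lemma}
\begin{proof}
Take scales $r_j=100^jr_0$, with $\sqrt s\le r_0<100\sqrt s$ and $r_k=s$. Put
\[
\Lambda_j=J^jr_0/2,\qquad\ell_0=-\delta/2,\qquad\ell_{j+1}=\ell_j-r_j^{-1/4}.
\]
Let $T_j(x)$ be the infimum of $\max_\gamma R$ over $(x,r_j)$-crossings of length at most $\Lambda_j$. We show by induction that
\begin{equation}\label{induct}
\sup_x\p(T_j(x)<\ell_j)\le q\qquad(0\le j\le k).
\end{equation}
For $j=0$ no crossing is that short.

Suppose that $T_{j+1}(x)<\ell_{j+1}$, and take a crossing which shows this. Let $\gamma_1$ be its initial piece, stopped on first reaching distance $18r_j$ from the starting point. Define $\gamma_2$ in the same way from the other end. These pieces have diameters in $[18r_j,36r_j]$ and are at distance at least $64r_j$. There are two cases.

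\emph{Case 1: one piece has an $\alpha$-thin subpath of diameter $D\ge13r_j$.} Consider the square of side $(1-\alpha/2)D$ which is concentric and aligned with the corresponding rectangle. The subpath crosses this square, with a margin of $\alpha D/4\ge3\alpha r_j$ at every side. Discretize the center, side and orientation. We obtain a deterministic family of at most $C$ squares as in Step 4, with $r=r_j$, such that for one member $Q$ the subpath crosses every $Q+v$ with $|v|\le\alpha r_j$. Then $G_Q\le-\delta/2$. By Lemma \ref{squares}, this case has probability at most $C/A^2$. We fix $A$ so that this is at most $q/2$.

\emph{Case 2: there is no such subpath.} By Lemma \ref{tort}, each of $\gamma_1,\gamma_2$ has $J$ non-overlapping subpaths of diameter at least $6r_j$. In each, one of these has length at most $\Lambda_{j+1}/J=\Lambda_j$. Hence there are $x_1,x_2\in r_j\Z^2$ with $|x_1-x_2|\ge60r_j$ and
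\[
T_j(x_1)<\ell_{j+1},\qquad T_j(x_2)<\ell_{j+1}.
\]
There are at most $10^{11}$ possible pairs. Apply Lemma \ref{decouple} to the functions $\min\{1,r_j^{1/4}(\ell_j-T_j(x_n))_+\}$, $n=1,2$. By (P2) and the induction hypothesis, this case has probability at most
\begin{equation}\label{rec}
4\cdot10^{11}\,q^2\exp\big(Cr_j^{-1/2}\log^2q\big),
\end{equation}
which is at most $q/2$ for large $s$. This proves \eqref{induct}.

We now remove the restriction on length. With probability $1-o(1)$, the function $R$ is $s$-Lipschitz on $B(x,3s)$. On this event, an $(x,s)$-crossing in $\{R<-2\delta/3\}$ can be replaced by a self-avoiding path on the grid $s^{-2}\Z^2$, with short segments added at its ends. This yields a crossing of length at most $Cs^4$ on which $R<-2\delta/3+C/s$. Since $\Lambda_k\ge s^6/C$ and $\ell_k\ge-\delta/2-Cs^{-1/8}$, it follows for large $s$ that $T_k(x)<\ell_k$. Finally, \eqref{curv} allows us to replace $R$ by $R^*$ at a cost of $o(1)$.
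\end{proof}

\subsection*{Step 6: Larger scales}
\begin{proof}[Proof of Proposition \ref{decay}]
Now take $r_j=100^js$, $\ell_0=-2\delta/3$ and $\ell_{j+1}=\ell_j-r_j^{-1/4}$. For large $s$, every $\ell_j$ exceeds $-\delta$. We claim that $\{R^*<\ell_j\}$ contains an $(x,r_j)$-crossing with probability at most $q_j:=(2q)^{(3/2)^j}$.

The case $j=0$ is Lemma \ref{seed}. As in Case 2, a crossing at scale $r_{j+1}$ contains two well separated crossings at scale $r_j$, and there is now no condition on length. Its probability is thus bounded by \eqref{rec} with $q_j$ in place of $q$. The exponent there is at most $Cs^{-1/2}(9/40)^j$. For large $s$ the bound is therefore at most $10^{12}q_j^2\le q_{j+1}$, which proves the claim.

For large $r$, choose the largest $j$ with $r_j\le r/5000$. A path as in the proposition contains an $(x',r_j)$-crossing for one of at most $C$ fixed points $x'$. The estimate follows because $\log(3/2)/\log100>1/12$.
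\end{proof}

\begin{proof}[Proof of Theorem \ref{thmeuc}]
Take $s$ so large that $3t\le t_0$. By Lemma \ref{lift}, Proposition \ref{decay}, duality and the Borel--Cantelli lemma, $\{V>\delta\}$ crosses both $[0,2^{k+1}]\times[0,2^k]$ and $[0,2^k]\times[0,2^{k+1}]$ lengthwise for all large $k$. These crossings contain an unbounded path. Lifting it to the graph of $H$ gives a path in $\{f>\delta\}$. The same argument applies to $-f$.

For $|\ell|\le\delta$, the set $\{f=\ell\}$ separates the two paths in $\re^3$, so one of its components does. A bounded set cannot separate two unbounded paths.
\end{proof}

\section{Common proof}\label{seccommon}
We prove Theorem \ref{common}. All parameters of Section \ref{secsurf} are now fixed, and constants may depend on them. We work in the metric $\lambda^2g$ and put $m=\lambda^{\beta/(20d)}$.

Let $\gamma$ be a unit speed geodesic with a parallel orthonormal normal frame $e_2,\dots,e_d$. Define a field on $\re^d$ by
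\[
F(x):=f_\lambda\big(\exp_{\gamma(x_1)}(x_2e_2+\dots+x_de_d)\big).
\]
We call the $x_1$-axis simply the axis. Within distance $O(m)$ of it, the pulled-back metric is Euclidean up to an error $O(m^2/\lambda^2)$. All estimates below are uniform in $\gamma$ and the frame.

\subsection*{Step 1: Local coupling}
\begin{Lemma}\label{couple}
For large $\lambda$ and every point $x_*$ of the axis, $F$ can be coupled with the MRW $f$ so that, with probability at least $1-\lambda^{-10}$,
\[
\|F-f\|_{C^1(B(x_*,100m))}\le m^{-3},\qquad\|f\|_{C^2(B(x_*,100m))}\le m^{1/4}.
\]
\end{Lemma}
\begin{proof}
Take a grid of mesh $m^{-8}$ in $B(x_*,101m)$. It has $O(m^{9d})$ points. By (A2), the covariance matrices of the two fields on this grid differ by $O(m^{9d}\lambda^{-\beta})$ in operator norm. Their square roots thus differ by $O(m^{-11d/2})$. Apply both square roots to the same standard Gaussian vector, and extend to the whole fields by their conditional laws.

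Outside an event of super-polynomially small probability, the grid values differ by at most $m^{-8}$ and, by (A1), both $C^2$ norms are at most $m^{1/4}$. Then $|F-f|\le Cm^{-31/4}$. Interpolation between $C^0$ and $C^2$ gives $\|F-f\|_{C^1}\le Cm^{-15/4}$.
\end{proof}

\subsection*{Step 2: A surface along the geodesic}
Define $I'_{ij}$ by \eqref{obs}, with $F$ in place of $f$ and the integral restricted to $B(i,m)$. Take $N$ and $(U_i)$ as in Section \ref{secsurf}, independent of $F$, and put $\zeta'=\kappa I'+N$. Apply the rule of Step 2 of that section to $(\zeta',U)$ to obtain signs $\ep'$. Finally, define $H'$ and $V'$ by \eqref{surface}, using $\ep'$ and $F$. This gives one continuous surface along the entire geodesic.

\begin{Lemma}\label{transfer}
Let $x_*$ lie on the axis. Let $\mathcal P$ be a measurable property of closed subsets of $\re^2$ which depends only on their intersection with $B(x_*,20m)$ and is preserved when the set is enlarged. For large $\lambda$,
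\[
\p(\{V'\le\delta\}\text{ has }\mathcal P)\le2\,\p(\bad\text{ has }\mathcal P)^{1/2}+2\lambda^{-10}.
\]
\end{Lemma}
\begin{proof}
Use the coupling of Lemma \ref{couple}, independently of $(N,U)$. Only the $O(m^2)$ sites in $B(x_*,30m)$ matter. The weights in \eqref{obs} are Schwartz functions. So outside an event of probability $2\lambda^{-10}$, determined by $(F,f)$, the bounds of Lemma \ref{couple} hold and $\|I'-I\|_{\ell^2}\le Cm^{-2}$ on these sites. Condition on such a pair $(F,f)$.

Let $\widetilde V$ be given by \eqref{surface} with the signs $\ep'$ and the field $f$. The height in \eqref{surface} is a Lipschitz function of $f_z$. Hence $|V'-\widetilde V|\le Cm^{-11/4}<\delta$ on $B(x_*,20m)$, and there $\{V'\le\delta\}\subseteq\{\widetilde V\le2\delta\}$.

Now $\widetilde V$ is obtained from $V$ by replacing $N$ with $N+\kappa(I'-I)$. Since $\Cov(N)\ge\frac12\mathrm{Id}$, the likelihood ratio of this shift has second moment at most $\exp(Cm^{-4})\le4$. Apply the Cauchy--Schwarz inequality, average over $(F,f)$, and use Lemma \ref{lift}.
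\end{proof}

\subsection*{Step 3: Most pairs on a geodesic are joined}
Let $r\ge100$ and $B_0\ge1$. Call a pair $(x,y)\in M\times M$ \emph{joined} if $|\nabla f_\lambda|\le B_0$ on $B(x,5r)\cup B(y,5r)$, and there are a positive nodal domain $\Omega_+$ and a negative nodal domain $\Omega_-$ such that
\begin{itemize}
\item each of them contains a point with $|f_\lambda|>\delta/2$ in $B(x,4r)$, and also one in $B(y,4r)$;
\item if $d=3$, the ball $B(y,4r)$ contains a closed curve in $\Omega_+$ and a closed curve in $\Omega_-$ with odd linking number.
\end{itemize}
This notion depends only on $f_\lambda$. Let $D$ be the diameter of $(M,\lambda^2g)$, which is a constant multiple of $\lambda$.

\begin{Lemma}\label{geod}
For every $\eta>0$ there are $r$ and $B_0$ such that, with probability $1-o(1)$, the pair $(\gamma(t_1),\gamma(t_2))$ is joined for all but a fraction $\eta$ of $(t_1,t_2)\in[0,2D]^2$.
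\end{Lemma}
\begin{proof}
Consider the rectangle $\mathcal R=[-5m,2D+5m]\times[-5m,5m]$. Cover it by $O(\lambda)$ discs $B(x_*,10m)$ centered on the axis. By Proposition \ref{decay}, Lemma \ref{transfer} and a union bound, with probability $1-o(1)$,
\begin{equation}\label{global}
\text{no path in $\{V'\le\delta\}$ of diameter at least $m/100$ meets $\mathcal R$.}
\end{equation}
Call a point $x$ of the axis \emph{good} if
\begin{enumerate}[label=(\alph*)]
\item for each $u\in[r,m]$, no path in $\{V'\le\delta\}$ of diameter at least $u/100$ meets $B(x,u)$;
\item $|\nabla F|\le B_0/2$ on the $d$-dimensional ball $B(x,6r)$.
\end{enumerate}

Consider condition (a) for $\bad$ and all $u\ge r$, and condition (b) for $f$ with $B_0/3$ in place of $B_0/2$. Choose $r$ and then $B_0$ so that each fails with probability at most $\eta/40$ at every point. For (a), this is possible by summing Proposition \ref{decay} over dyadic scales.

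Both $f$ and $(X,\ep)$ are mixing under translation by $2L$ along the axis, since their Gaussian covariances tend to zero. By the ergodic theorem, with probability $1-o(1)$, each condition fails on at most a fraction $\eta/20$ of a given segment of length $m$. Lemmas \ref{couple} and \ref{transfer} carry this over to (a) and (b) themselves. Divide $[0,2D]$ into such segments and apply Markov's inequality to the number of exceptional ones. With probability $1-o(1)$, all but a fraction $\eta/4$ of the points of $[0,2D]$ are good.

Suppose that \eqref{global} holds and that $x\in[0,2D]$ is good. By (a) with $u=3r$ and duality, $\{V'>\delta/2\}$ contains circuits around the annuli of radii $r$ and $1.1r$ centered at $x$ and at $x+(r,0)$. We claim that all these circuits, over all good $x$, lie in one component of $\{V'>\delta/2\}\cap\mathcal R$.

If not, some component $\mathcal C$ of $\{V'\le\delta/2\}\cap\mathcal R$ separates two of them in $\mathcal R$. By \eqref{global}, $\diam\mathcal C\le m/100$. The circuits are at distance at least $4m$ from $\partial\mathcal R$, so one of them, belonging to a good point $x$, lies in the convex hull of $\mathcal C$. Then $\diam\mathcal C\ge2r$, and $\mathcal C$ meets $B(x,3\diam\mathcal C)$. This contradicts (a) and proves the claim.

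Lifted to the graph of $H'$ and mapped to $M$, the circuits therefore lie in a single positive nodal domain $\Omega_+$. Repeat the construction for $-f_\lambda$, with $e_2$ and $e_3$ exchanged, to obtain a negative domain $\Omega_-$.

Let $y$ be good for both constructions. Take the positive circuit centered at $y$ and the negative circuit centered at $y+(r,0)$. When $d=3$, they wind once around the tubes of radius $r/5$ about two round circles of radius $r$. These circles lie in perpendicular planes and each passes through the center of the other. The tubes are disjoint, so the circuits have linking number $\pm1$. Thus any two points which are good for both constructions form a joined pair. The other pairs make up a fraction at most $\eta$.
\end{proof}

\subsection*{Step 4: Concluding the existence of a giant}
Choose the initial vector of $\gamma$ according to normalized Liouville measure. By Lemma \ref{geod}, Fubini's theorem and Markov's inequality, $f_\lambda$ has the following property with probability $1-o(1)$: the triples $(\gamma,t_1,t_2)$ whose pair is not joined have normalized measure at most $2\eta$.

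Restrict to $t_1\in[0,D]$ and $t_2-t_1\in[0,D]$, and use invariance of Liouville measure under the geodesic flow. The set of $(\gamma,u)$, $u\in[0,D]$, for which $(\gamma(0),\gamma(u))$ is not joined then has normalized measure at most $8\eta$. In the original metric, $(\gamma,u)\mapsto(\gamma(0),\gamma(u))$ is a fixed smooth map from a compact manifold onto $M\times M$. Its Jacobian is bounded, so the pairs which are not joined form a fraction at most $C_M\eta$ of $M\times M$. Fix $\eta=1/(2C_M)$.

Some $x\in M$ is then joined to at least half of the points of $M$. Each nodal domain occurring for this $x$ contains a ball of radius $\delta/(2B_0)$ inside $B(x,5r)$. So there are only boundedly many such domains, and one pair $(\Omega_+,\Omega_-)$ serves a set of points $y$ of volume at least $c\lambda^d$. From this set choose $c'\lambda^d$ points $y_j$ such that the balls $B_j=B(y_j,5r)$ are disjoint. Each $B_j$ contains a ball of radius $\delta/(2B_0)$ in $\Omega_+$ and one in $\Omega_-$. After rescaling, this proves (G1).

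For large $\lambda$, assumptions (A1) and (A2) make $(f_\lambda(x),\nabla f_\lambda(x))$ non-degenerate. By Bulinskaya's lemma, zero is almost surely a regular value. Let $M_-$ be the component of $M\setminus\overline{\Omega_+}$ containing $\Omega_-$, let $M_+=M\setminus M_-$, and let $\Sigma$ be their common boundary. Both $M_+$ and $M_-$ are connected. By the Mayer--Vietoris sequence, $\Sigma$ is a union of at most $b_1(M)+1$ nodal components.

In each $B_j$, the hypersurface $\Sigma$ separates two balls of fixed radius. The relative isoperimetric inequality bounds the volume of $\Sigma\cap B_j$ below by a positive constant. Some component of $\Sigma$ therefore has volume at least $c\lambda^d$ in the metric $\lambda^2g$, that is, $c\lambda$ in the metric $g$. This proves (G2).

Finally let $d=3$ and use coefficients in $\Z_2$. Let $\gamma_j^\pm\subset\Omega_\pm\cap B_j$ be the linked curves. They are null-homologous in $M$, and the linking number of $\gamma_j^+$ with $\gamma_k^-$ is one if $j=k$ and zero otherwise. A cycle which bounds in $M_+$ has linking number zero with each $\gamma_k^-$. Hence the classes $[\gamma_j^+]$ are linearly independent in $H_1(M_+)$. They vanish in $H_1(M)$, so by the Mayer--Vietoris sequence they lie in the image of $H_1(\Sigma)$. Thus $\dim H_1(\Sigma)\ge c'\lambda^3$, and (G3) holds for one of the boundedly many components of $\Sigma$. If $b_1(M)=0$, then $\Sigma$ is connected. This proves Theorem \ref{common}.\qed

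\section{Proofs of Theorems \ref{thmsph}, \ref{thmman} and \ref{thmarw}}\label{secex}
Normalize each field so that its variance has average one over $M$. We only need to check (A2). Indeed, (A2) bounds the pointwise variance. The fields are sums of independent multiples of eigenfunctions with eigenvalue $O(\lambda^2)$, so the variance of $(\lambda^{-2}\Delta)^kf_\lambda(x)$ is then bounded for every $k$. Interior elliptic estimates at the wavelength scale give (A1).

\begin{proof}[Proof of Theorem \ref{thmsph}]
By Laplace's formula for Gegenbauer polynomials, the covariance at angle $u/n$ is
\[
\e\big(\cos(u/n)+i\theta_1\sin(u/n)\big)^n,
\]
with $\theta$ uniform on $\mathbb S^{d-1}$. For $u\le n^{1/4}$ this equals $K(u)+O(n^{-1/2})$. So (A2) holds with $\beta=1/4$. The last assertion follows from $b_1(\mathbb S^3)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmman}]
H\"ormander's theorem \cite{Hor} states that, uniformly near the diagonal and in normal coordinates at $y$,
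\[
\sum_{\lambda_j\le\lambda}\phi_j(x)\phi_j(y)=(2\pi)^{-d}\int_{|k|\le\lambda}e^{i\Psi(x,y,k)}dk+O(\lambda^{d-1}),
\]
where $\Psi(x,y,k)=k\cdot(x-y)+O(|k||x-y|^2)$. Subtract the same formula at $\lambda-W$ and normalize. At distance $u/\lambda$, the covariance equals
\[
K(u)+O\big(1/W+uW/\lambda+u^2/\lambda\big).
\]
Since $\eta\le1/2$, this gives (A2) with $\beta=\eta/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmarw}]
The covariance at displacement $ue/\lambda$, with $|e|=1$, is the average of $\cos(u\,e\cdot k/\sqrt n)$ over the lattice points with $|k|^2=n$. The distribution function of $e\cdot k/\sqrt n$ differs from that of $\theta_1$ by at most the cap discrepancy. Integration by parts shows that the covariance differs from $K(u)$ by at most $2un^{-\eta}$. So (A2) holds with $\beta=\min\{\eta,1\}/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and A. Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} 99 (1999).
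\bibitem{BMW} D. Beliaev, S. Muirhead and I. Wigman, Mean conservation of nodal volume and connectivity measures for Gaussian ensembles, arXiv:1901.09000.
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003).
\bibitem{Caf} L. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, \emph{Comm. Math. Phys.} 214 (2000).
\bibitem{Cha} S. Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.
\bibitem{DRRV} H. Duminil-Copin, A. Rivera, P.-F. Rodriguez and H. Vanneuville, Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\ge3$, arXiv:2108.08008.
\bibitem{Hor} L. H\"ormander, The spectral function of an elliptic operator, \emph{Acta Math.} 121 (1968).
\bibitem{Mui} S. Muirhead, A sprinkled decoupling inequality for Gaussian processes and applications, arXiv:2302.06309.
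\bibitem{MRV} S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. K\"ohler-Schindler, The phase transition for planar Gaussian percolation models without FKG, arXiv:2010.11770.
\bibitem{MW} S. Muirhead and I. Wigman, The giant component of excursion sets of spherical Gaussian ensembles: existence, uniqueness, and volume concentration, arXiv:2406.09659.
\bibitem{NS} F. Nazarov and M. Sodin, On the number of nodal domains of random spherical harmonics, \emph{Amer. J. Math.} 131 (2009).
\bibitem{NS2} F. Nazarov and M. Sodin, Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions, \emph{J. Math. Phys. Anal. Geom.} 12 (2016).
\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.
\bibitem{Pri} L. Priya, Concentration for nodal component count of Gaussian Laplace eigenfunctions, arXiv:2012.10302.
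\bibitem{Riv} A. Rivera, High-dimensional monochromatic random waves approximate the Bargmann--Fock field, preprint, 2021.
\bibitem{Sar} P. Sarnak, Topologies of the zero sets of random real projective hyper-surfaces and of monochromatic waves, lecture, 2017.
\bibitem{SW} P. Sarnak and I. Wigman, Topologies of nodal sets of random band-limited functions, \emph{Comm. Pure Appl. Math.} 72 (2019).
\end{thebibliography}
\end{document}
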